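\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathbb D}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
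\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Minimal Selmer ranks]{Minimal Selmer ranks for symplectic Galois representations without the Panchishkin condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $n\geq1$. We study the $2n$-dimensional symplectic self-dual $p$-adic representations $V_f$ attached to the eigenforms $f$ of fixed level and growing weight $(k,0,\dots,0)$ on a definite group $\mathrm{SO}(2n+1)$. For every sufficiently small level and every imaginary quadratic field $K$ in which $p$ splits, we find a single dihedral Artin representation $\sigma$ with the following property: the Bloch--Kato Selmer rank of $V_f\otimes\sigma$ is at most one whenever $V_f$ is irreducible over $K$, apart from a set of $f$ of density zero. Without any twist, we show that at suitable levels a positive proportion of the $V_f$ have Selmer rank zero and a positive proportion have Selmer rank one. We make no assumption on ordinarity, slopes, residual representations or Iwasawa invariants. The key input is that, in an analytic family with only one unbounded pair of Hodge--Tate weights, the Bloch--Kato condition at $p$ is generically one of two fixed Lagrangian subbundles.
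\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{$p$-parity and minimalist conjectures}
Throughout, $p$ is an odd prime and an isomorphism $\bar\Q_p\cong\mathbb C$ is fixed. A $p$-adic representation $V$ of $G_\Q$ is \emph{symplectic self-dual} if it has a perfect, alternating, equivariant pairing with values in $\bar\Q_p(1)$. For a geometric such $V$, let $r(V)=\dim H^1_f(\Q,V)$ be the rank of its Bloch--Kato Selmer group \cite{BK}, and let $W(V)=\pm1$ be its root number. If $V$ is pure, the $p$-parity conjecture asserts that $W(V)=(-1)^{r(V)}$. Much of the interest of this conjecture comes from the belief that it usually determines the rank itself.

\begin{conjecture}[Minimalist conjecture]\label{min}
In a natural family of irreducible symplectic self-dual geometric representations, $r(V)\leq1$ outside a subset of density zero.
\end{conjecture}

Together, the two conjectures give $r(V)=(1-W(V))/2$ for almost all $V$.

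\subsection{Previous works}
The $p$-parity conjecture is known for elliptic curves over $\Q$ \cite{DD}. Its invariance in $p$-adic families was proved by Nekov\'a\v r \cite{Ne2} under the Panchishkin condition, and by Pottharst--Xiao \cite{PX} in finite slope. Garai--Jha--Shekhar \cite{GJS} prove its invariance under congruences between Panchishkin representations of any dimension, assuming that a cyclotomic Selmer group is cotorsion with $\mu=0$. In dimension two, Burungale--Kobayashi--Nakamura--Ota \cite{BKNO} need no such hypotheses. They decompose $H^1(\Q_p,V)$ into two Lagrangian lines that vary in families, and the Bloch--Kato subgroup is always one of them.

The main evidence for Conjecture \ref{min} concerns elliptic curves. Ranks zero and one each occur for a positive proportion of curves \cite{BSh,BSk}, and Smith \cite{Sm} proved the conjecture for $p=2$ in quadratic twist families. Greenberg \cite{Gr} proposed an analytic version for Hida families. Bella\"iche \cite{Be} studied the semicontinuity of Selmer ranks in analytic families. In higher dimension there are upper bounds that assume the non-vanishing of an $L$-value or of a cycle class, such as \cite{LTXZZ}. We know of no published result on the density of small Selmer ranks when the dimension is arbitrary and the weight grows.

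\subsection{Aim of the article}
We aim to bound the Selmer rank itself, in every even dimension, in a family that contains \emph{all} eigenforms of the given level and weights. No Panchishkin filtration is available in such a family. Eigenvarieties do not supply a substitute: an affinoid piece of an eigenvariety contains a bounded number of forms of each weight, while our family has about $k^{2n-1}$ forms of weight $k$.

\subsection{Main results on the minimalist conjecture}
Let $Q$ be a positive definite quadratic form in $2n+1$ variables over $\Q$, and let $G=\mathrm{SO}(Q)$. A \emph{level} is a compact open subgroup $U=\prod U_\ell$ of $G(\mathbb A_f)$ such that $U_p$ stabilizes a lattice in $\Q_p^{2n+1}$ and acts trivially on it modulo $p$. Put $h=\#\,G(\Q)\backslash G(\mathbb A_f)/U$.

Let $\FF_k$ be a basis of Hecke eigenforms for the automorphic forms of level $U$ with values in the harmonic polynomials of degree $k$. Put $\FF=\bigcup_k\FF_k$ and $\FF(X)=\bigcup_{k\leq X}\FF_k$, so that $\#\FF(X)\sim 2hX^{2n}/(2n)!$. A subset of $\FF$ is \emph{negligible} if it meets $\FF(X)$ in $O(X^{2n-1/2})$ elements. Each $f\in\FF$ has a symplectic self-dual Galois representation $V_f$ of dimension $2n$ (\S\ref{forms}).

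\begin{theorem}\label{densityone}
Let $n\geq 1$, $Q$ and $U$ be arbitrary, and let $K$ be an imaginary quadratic field in which $p$ splits. There is a ring class character $\chi\neq1$ of $K$ of $p$-power order such that, with $\sigma=\mathrm{Ind}_K^\Q\chi$, the set
\[
\{f\in\FF:\ V_f|_{G_K}\text{ is irreducible and } r(V_f\otimes\sigma)\geq2\}
\]
is negligible.
\end{theorem}

Here $\sigma$ is orthogonal, so $V_f\otimes\sigma$ is symplectic self-dual. The essential point is that $\sigma$ does not depend on $f$ or on $k$. Thus Conjecture \ref{min} holds, with a power saving, for the twists by $\sigma$ of the $V_f$ that are irreducible over $K$. If one $V_f$ is irreducible over $K$, then so is a proportion at least $1/h$ of them, by Theorem \ref{equi}.

For the representations $V_f$ themselves we have a relative statement.

\begin{theorem}\label{relative}
Let $f_0\in\FF$ be tempered \textup{(\S\ref{forms})}. Then the $f\in\FF$ with $r(V_f)\leq r(V_{f_0})+1$ have lower density at least $1/h$.
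\end{theorem}

\subsection{Proof ideas, novelty and difficulty}
The difficulty is that the Hodge--Tate weights are unbounded, so there is no evident reason for $H^1_f(\Q_p,V_f)$ to vary analytically with $f$. However, only one pair of weights moves. The other weights contribute, through the exponential map, an isotropic subspace of $H^1_f(\Q_p,V_f)$ of codimension one, and this subspace does vary analytically. It lies in exactly two Lagrangians. This gives the following result, where $a$-admissibility (Definition \ref{adm}) says in particular that all but one of the positive weights are at most $a$.

\begin{theorem}\label{two}
Let $R$ be an affinoid domain over $\Q_p$, and let $\tau:G_{\Q,S}\to R$ be a continuous pseudocharacter of dimension $2n$. For a point $x$ of $R$, let $V_x$ be the semisimple representation with trace $\tau_x$. Fix $a\geq0$, and suppose that the set $Z$ of points where $V_x$ is $a$-admissible is Zariski dense. Then there exist
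\begin{itemize}
\item a domain $R'$ finite over $R$, and a non-zero $F\in R$,
\item a finite $R'$-module $M$ with a continuous action of $G_{\Q,S}$,
\item two direct summands $\LL_+,\LL_-$ of the free $R'[1/F]$-module $H^1(\Q_p,M)[1/F]$,
\end{itemize}
with the following property. If $y$ is a point of $R'[1/F]$ above $x\in Z$, then $M_y\cong V_x$, the fibres $\LL_{\pm,y}$ are Lagrangian subspaces of $H^1(\Q_p,V_x)$, and $H^1_f(\Q_p,V_x)$ is one of them.
\end{theorem}

The model is the case $n=1$ in \cite{BKNO}. The interpolation of de Rham periods of bounded weight is due to Berger--Colmez \cite{BeCo} and, when only some weights are fixed, to Shah \cite{Sha}.

We next need to convert Zariski genericity into density. We write the Hecke operators as matrices over a completed ring of differential operators, and compute ranks over its skew field of fractions. This is in the spirit of Ardakov--Wadsley \cite{AW} and Fu \cite{Fu}. It shows that the eigenforms equidistribute towards \emph{finitely many} prime ideals of an affinoid algebra.

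Combined with Theorem \ref{two}, this reduces Theorem \ref{densityone} to making finitely many Selmer groups small by one twist. Lowering Selmer ranks by twisting is an idea of Mazur--Rubin \cite{MR}. Since we assume nothing modulo $p$, we carry it out in characteristic zero. We use Taylor--Wiles patching \cite{TW} and a tame height pairing of the kind found in \cite{MT,Ne1}.

\subsection{Application to Selmer ranks zero and one}
Starting from a well-chosen endoscopic form, we obtain both ranks without any twist.

\begin{maintheorem}\label{positive}
For every $n\geq1$ and every odd prime $p$, there are a form $Q$ and a level $U_0$ such that, for every level $U\subset U_0$, each of the sets
\[
\{f\in\FF: r(V_f)=0\},\qquad \{f\in\FF: r(V_f)=1\}
\]
has lower density at least $1/(2h)$. This remains true if one counts only the $f$ whose transfer to $\mathrm{GL}_{2n}$ is cuspidal.
\end{maintheorem}

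We do not prove Conjecture \ref{min} for the untwisted family. Nor do we prove the $p$-parity conjecture, which would say which of the ranks $0$ and $1$ a given form has. Our results use the endoscopic classification \cite{Ar,Is}, whose remaining inputs are supplied by the preprints \cite{AGIKMS,HD}.

\medskip
\noindent\textbf{Structure of the article:} Section \ref{prelim} collects the results that we quote. Theorem \ref{two} is proved in \S\ref{local}, and its consequences for Selmer groups are in \S\ref{selmer}. Section \ref{dist} contains the equidistribution theorem and \S\ref{twists} the twisting argument. Theorems \ref{densityone} and \ref{relative} are deduced in \S\ref{proofs}, and Theorem \ref{positive} in \S\ref{cases}.

\section{Preliminaries}\label{prelim}

The letter $S$ denotes a finite set of primes containing $p$. The letter $K$ denotes an imaginary quadratic field, unramified outside $S$, in which $p=\p\bar\p$ splits, and $\eta$ is its quadratic character. The cyclotomic character $\chi_p$ has Hodge--Tate weight $1$. Points of affinoid algebras take values in $\bar\Q_p$. We write $\Fib(A\to B)=\mathrm{Cone}(A\to B)[-1]$ and $h^1=\dim H^1$.

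\subsection{Admissible representations}
\begin{definition}\label{adm}
Let $a\geq0$. A representation $V$ of $G_{\Q,S}$ of dimension $2n$ is \emph{$a$-admissible} if it is symplectic self-dual, de Rham at $p$, and pure of weight $-1$ at every prime, and if exactly $n-1$ of its Hodge--Tate weights lie in $[1,a]$.
\end{definition}

Purity refers to the Weil--Deligne representations. For such $V$ it gives
\begin{equation}\label{pure}
\RG(L,V)=0\ \text{ for } L/\Q_\ell \text{ finite and } \ell\neq p,\qquad D_{\rm crys}(V)^{\varphi=1}=0 .
\end{equation}
In particular $H^0(\Q_p,V)=H^2(\Q_p,V)=0$. The space $H^1(\Q_p,V)$ has dimension $2n$. Its cup product is perfect and symmetric, and $H^1_f(\Q_p,V)$ is Lagrangian \cite[Prop.~3.8]{BK}.

For a subspace $\LL\subset H^1(\Q_p,V)$, let $S_\LL(V)$ be the space of classes in $H^1(G_{\Q,S},V)$ whose localization at $p$ lies in $\LL$. If $\chi$ is a finite order character of $G_K$ that is trivial on the decomposition groups above $p$, define $S_{\LL,\LL'}(K,V\otimes\chi)$ in the same way, with the condition $\LL$ at $\p$ and $\LL'$ at $\bar\p$. By \eqref{pure} these spaces do not change when $S$ is enlarged. For $\LL=\LL'=H^1_f(\Q_p,V)$ they are the Bloch--Kato Selmer groups.

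\subsection{Cohomology in families}
We write $D$ for the $(\varphi,\Gamma)$-module over the Robba ring attached to a representation of $G_{\Q_p}$, and $t$ for Fontaine's period of $\Q_p(1)$. We use the following facts.
\begin{enumerate}
\item[(F1)] For locally free representations over an affinoid algebra, $V\mapsto D$ is exact and commutes with base change, and $\RG(D)=\RG(\Q_p,V)$. The complexes $\RG(t^jD)$ are perfect, commute with derived base change, and satisfy Tate duality \cite[\S\S2.2, 2.3, 4.4]{KPX}.
\item[(F2)] If $V$ is de Rham and $i\leq j$, then $H^0(t^iD/t^jD)=\Fil^iD_{\rm dR}(V)/\Fil^jD_{\rm dR}(V)$. For $j=0$ the boundary map to $H^1(D)$ is the Bloch--Kato exponential \cite[\S2]{Na}.
\item[(F3)] Let $M$ be a finite module over an affinoid algebra, with a continuous action of $G_{\Q,S}$, $G_{K,S}$ or $G_{\Q_p}$. Its continuous cohomology is bounded and finitely generated, and commutes with derived base change \cite[\S1]{Po}.
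\item[(F4)] Let $R$ and $\tau$ be as in Theorem \ref{two}. There are a domain $R'$ finite over $R$ and a finite torsion-free $R'$-module $M$, with continuous Galois action, which on a dense Zariski open set is locally free with fibres $V_x$. There is a blow-up $\mathcal Y\to\Sp R'$, centred outside this open set, on which the strict transform $\mathcal V$ of $M$ is locally free. For every $y\in\mathcal Y$ above $x$ we have $\mathcal V_y^{\rm ss}\cong V_x$ \cite[Lemma 7.8.11]{BC1}.
\end{enumerate}

\subsection{Eigenforms and their Galois representations}\label{forms}
Let $P_k$ be the space of homogeneous polynomials of degree $k$ on $\Q_p^{2n+1}$, and $H_k$ the subspace of harmonic ones. Then $P_k=H_k\oplus QP_{k-2}$. For $N=P_k$ or $H_k$, put
\[
\mathcal A(N)=\{f:G(\Q)\backslash G(\mathbb A_f)\to N\ :\ f(gu)=u_p^{-1}f(g)\text{ for }u\in U\}.
\]
Since $U_p$ is torsion-free, $\mathcal A(N)\cong N^h$. Choose $S$ so that $U_\ell$ is hyperspecial for $\ell\notin S$. The Hecke operators away from $S$ act semisimply. They are given by $h\times h$ matrices over $\Z_p[U_p]$ that do not depend on $N$. The set $\FF_k$ is an eigenbasis of $\mathcal A(H_k)\otimes\bar\Q_p$.

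Each $f\in\FF_k$ has an Arthur parameter $\boxplus_j\Pi_j[d_j]$, with $\Pi_j$ self-dual and cuspidal, that matches its Satake parameters and infinitesimal character \cite{Ar,Is,Shi}. We call $f$ \emph{tempered} if all $d_j=1$, and \emph{stable} if moreover there is only one summand. The Galois representations of the $\Pi_j$ give a semisimple symplectic self-dual representation $V_f$ of $G_{\Q,S}$ \cite{Shi,BC2}. The coefficients of the characteristic polynomial of $\Frob_\ell$ on $V_f$ are the eigenvalues of fixed Hecke operators defined over $\Z[1/\ell]$. At $p$, $V_f$ is de Rham with Hodge--Tate weights
\[
1-n-k,\qquad 2-n,\ \dots,\ n-1,\qquad n+k .
\]
The representations of the $\Pi_j$ are pure and satisfy local--global compatibility \cite{Ca}. Hence $V_f$ is $(n-1)$-admissible if $f$ is tempered. If $V_f$ is irreducible, then $f$ is stable.

\section{Two local conditions at $p$}\label{local}

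Fix $a$. For a representation $V$ of $G_{\Q_p}$, define
\[
I=I(V)=\ker\big(H^1(D)\to H^1(t^{-a}D)\big),\qquad J=J(V)=\mathrm{im}\big(H^1(t^aD)\to H^1(D)\big).
\]

\begin{lemma}\label{IJ}
If $V$ is $a$-admissible, then $\dim I=n-1$, $J=I^\perp$, and $I\subset H^1_f(\Q_p,V)\subset J$. The kernel of $H^1(t^aD)\to H^1(D)$ also has dimension $n-1$.
\end{lemma}
\begin{proof}
For every $j$ we have $H^0(t^jD)\subset D_{\rm crys}(V)^{\varphi=1}=0$. By (F2), the exponential therefore maps $\Fil^{-a}D_{\rm dR}/\Fil^0D_{\rm dR}$ isomorphically onto $I$. So $I\subset H^1_f(\Q_p,V)$, and $\dim I$ is the number of weights in $[1,a]$.

Likewise the last kernel is $\Fil^0D_{\rm dR}/\Fil^aD_{\rm dR}$. Its dimension is the number of weights in $[1-a,0]$, which is $n-1$ by self-duality. The maps $t^aD\to D$ and $D\to t^{-a}D$ are Tate dual to each other, so $J=I^\perp$. Finally $H^1_f=(H^1_f)^\perp\subset I^\perp$.
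\end{proof}

Thus $J/I$ is a non-degenerate quadratic plane, and $H^1_f(\Q_p,V)/I$ is one of its two isotropic lines.

\medskip
\noindent\textbf{Proof of Theorem \ref{two}:}
Take $R'$, $M$, $\mathcal Y$ and $\mathcal V$ from (F4), and let $D$ be attached to $\mathcal V$. By (F1), the cohomology groups of $D$ and $t^{-a}D$ are coherent sheaves on $\mathcal Y$. Their direct images under the proper map $\mathcal Y\to\Sp R'$ are finite $R'$-modules.

Every non-zero element of $R'$ divides a non-zero element of $R$. So we can choose $F\neq0$ in $R$ such that, over $B=R'[1/F]$, the blow-up is an isomorphism and the following modules are free: $M$, the cohomology modules of $D$ and $t^{-a}D$, and the cokernel of $H^1(D)\to H^1(t^{-a}D)$. The formation of these modules then commutes with specialization. Put $H=H^1(\Q_p,M)\otimes B$, and let $\mathcal I\subset H$ be the kernel of the map to $H^1(t^{-a}D)$. It is a direct summand, with fibres $I(M_y)$.

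The points above $Z$ are Zariski dense. Hence $H^0$ and $H^2$ of $M$ at $p$ vanish over $B$, the module $H$ has rank $2n$, and $\mathcal I$ has rank $n-1$. After replacing $F$ by a multiple, the module of equivariant alternating pairings $M\times M\to B(1)$ also commutes with specialization. Some fibre contains a perfect pairing. Replacing $F$ again, we get a pairing on $M\otimes B$ that is perfect and induces a perfect symmetric pairing on $H$.

By Lemma \ref{IJ}, $\mathcal I$ is isotropic at a dense set of points, so it is isotropic. Thus $\mathcal I^\perp/\mathcal I$ is a non-degenerate quadratic module of rank two. After at most a quadratic extension of $R'$ and a further change of $F$, it is a sum of two isotropic lines. Let $\LL_\pm$ be their inverse images in $H$. At a point $y$ above $x\in Z$, the fibres $\LL_{\pm,y}$ are the two Lagrangians containing $I(V_x)$. By Lemma \ref{IJ}, one of them is $H^1_f(\Q_p,V_x)$. \qed

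\section{Selmer groups}\label{selmer}

\subsection{Comparison with the Bloch--Kato Selmer group}
\begin{lemma}\label{PT}
Let $V$ be $a$-admissible.
\begin{enumerate}
\item The image of $S_J(V)$ in $J/I$ is an isotropic line $\ell(V)$. Consequently $\dim S_J(V)=\dim S_I(V)+1$ and
\[
r(V)=\begin{cases}\dim S_I(V)+1&\text{if }\ell(V)=H^1_f(\Q_p,V)/I,\\ \dim S_I(V)&\text{otherwise.}\end{cases}
\]
\item We have $S_{J,I}(K,V)=0$ if and only if $S_I(V)=S_I(V\otimes\eta)=0$ and $\ell(V)\neq\ell(V\otimes\eta)$. In that case $\{r(V),r(V\otimes\eta)\}=\{0,1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Poitou--Tate duality and \eqref{pure}, the image of $H^1(G_{\Q,S},V)$ in $H^1(\Q_p,V)$ is Lagrangian. Its intersection with $J=I^\perp$ therefore maps onto a Lagrangian of $J/I$. This gives (1).

For (2), write a class over $K$ as $\kappa+\kappa'$, with $\kappa\in H^1(G_{\Q,S},V)$ and $\kappa'\in H^1(G_{\Q,S},V\otimes\eta)$. Its localizations at $\p$ and $\bar\p$ are $\kappa_p+\kappa'_p$ and $\kappa_p-\kappa'_p$. So it lies in $S_{J,I}$ exactly when $\kappa_p$ and $\kappa'_p$ lie in $J$ and agree modulo $I$. This proves the equivalence. If the two lines are distinct, exactly one of them is $H^1_f/I$.
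\end{proof}

\subsection{Variation in families}
We keep the hypotheses and notation of Theorem \ref{two} and its proof.

\begin{proposition}\label{semi}
Consider the two functions $x\mapsto\dim S_I(V_x)$ and $x\mapsto\dim S_{J,I}(K,V_x)$ on $Z$. Each takes its minimum at all points of $Z$ outside a proper Zariski closed subset of $\Sp R$.
\end{proposition}
\begin{proof}
For any representation $V$ of $G_{\Q,S}$, set
\begin{align*}
C_\Q(V)&=\Fib\big(\RG(G_{\Q,S},V)\oplus\RG(t^aD)\to\RG(D)\big),\\
C_K(V)&=\Fib\big(\RG(G_{K,S},V)\oplus\RG(t^aD)\to\RG(D)\oplus\RG(t^{-a}D)\big).
\end{align*}
The second map sends $(\kappa,\nu)$ to $(\kappa_\p-\nu,\kappa_{\bar\p})$. Both functors turn exact sequences into exact triangles. If $V$ is $a$-admissible, all the local $H^0$ vanish. Lemmas \ref{IJ} and \ref{PT} then give
\[
h^1(C_\Q(V))=n+\dim S_I(V),\qquad h^1(C_K(V))=n-1+\dim S_{J,I}(K,V).
\]
Let $C$ be either functor. By (F1) and (F3), the function $y\mapsto h^1(C(\mathcal V_y))$ is upper semicontinuous for the Zariski topology on the irreducible space $\mathcal Y$. It equals its minimum $m$ outside a proper closed subset. The image of that subset in $\Sp R$ is again proper and closed, because $\mathcal Y\to\Sp R$ is proper and generically finite. By (F4), $h^1(C(V_x))=m$ for $x$ in a dense open set.

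For an arbitrary point $x$, choose $y$ above it. Since $V_x=\mathcal V_y^{\rm ss}$, the long exact sequences give $m\leq h^1(C(\mathcal V_y))\leq h^1(C(V_x))$.
\end{proof}

\begin{proposition}\label{semitwist}
Let $y_0$ be a point of $B=R'[1/F]$ above $Z$. Let $\chi$ be a finite order character of $G_K$, trivial on the decomposition groups above $p$. Suppose that
\[
\dim S_{\LL_{\pm,y},\LL_{\pm,y}}(K,M_y\otimes\chi)\leq1
\]
for both signs and for all $\Gal(\bar\Q_p/\Q_p)$-conjugates $y$ of $y_0$. Then $\dim H^1_f(K,V_x\otimes\chi)\leq1$ for all $x\in Z$ outside a proper Zariski closed subset.
\end{proposition}
\begin{proof}
Enlarge $S$ so that $\chi$ is unramified outside it, and put $B'=B\otimes\Q_p(\chi)$. Over $B$ we have $\RG(\Q_p,M)\simeq H[-1]$. The Selmer groups in question are therefore the groups $H^1$ of the fibres of the complexes
\[
\Fib\Big(\RG(G_{K,S},M\otimes\chi)[1/F]\to\bigoplus_{v\mid p}(H/\LL_\pm)\otimes_BB'[-1]\Big).
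\]
By (F3) their dimensions are upper semicontinuous on $\Spec B'$. Each irreducible component of $\Spec B'$ contains a point given by a conjugate of $y_0$. So both dimensions are at most one on a dense open set, and the complement has non-dense image in $\Spec R$. Now apply Theorem \ref{two}.
\end{proof}

\section{Distribution of eigenforms}\label{dist}

\subsection{Hecke operators as differential operators}
Let $z_1,\dots,z_{2n+1}$ be coordinates on the lattice in the definition of a level. Let $\DD$ be the $p$-adic completion of the subring of the Weyl algebra $\Z_p[z,\partial]$ spanned by the $z^\alpha\partial^\beta$ with $|\alpha|=|\beta|$.

The ring $\DD/p$ is filtered by order. Its graded ring is the subring of the polynomial ring $\mathbb F_p[z,\xi]$ generated by the $z_i\xi_j$. So $\DD/p$ and $\DD$ are Noetherian domains, and $\DD$ has a skew field of fractions $\mathbb K$.

The ring $\DD$ acts on each $P_k$. The monomials with $|\beta|=k$ kill $P_j$ for $j<k$ and give a basis of $\mathrm{End}(P_k)$. It follows that $\DD$ acts faithfully on $\bigoplus P_k$. It also follows that the monomials with $|\beta|\leq X$ form a $\Z_p$-basis of the image $\DD_X$ of $\DD$ in $\prod_{k\leq X}\mathrm{End}(P_k)$, and that $\DD_X[1/p]$ is the whole product.

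For $u\in U_p$, Taylor's formula reads
\[
\phi(uz)=\sum_\beta\frac{((u-1)z)^\beta}{\beta!}\,\partial^\beta\phi(z).
\]
As $u\equiv1\pmod p$ and $p$ is odd, $U_p$ acts through $1+p\DD$. So each Hecke operator $T$ is an element of $M_h(\DD)$. It is congruent modulo $p$ to the matrix $T^{(0)}\in M_h(\Z_p)$ by which it acts in weight zero.

\begin{proposition}\label{affinoid}
There are an affinoid algebra $R$, a continuous pseudocharacter $\tau:G_{\Q,S}\to R$, points $x_f$ of $R$ with $V_{x_f}\cong V_f$, and a homomorphism $R\to M_h(\DD[1/p])$. Under it, $F\in R$ acts on each eigenvector $Q^jf$ by the scalar $F(x_f)$.
\end{proposition}
\begin{proof}
Every system of eigenvalues is congruent to one of weight zero, so only finitely many residual representations occur. The closed subring $\mathbf T$ of $\prod_f\bar\Z_p$ generated by the Hecke eigenvalues is thus a quotient of a finite product of universal pseudodeformation rings. By \cite{Ch} it is Noetherian and carries a continuous pseudocharacter. It is topologically generated by finitely many Hecke operators $T_1,\dots,T_d$.

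Let $c_j$ be the characteristic polynomial of $T_j^{(0)}$, so that $c_j(T_j)\in pM_h(\DD)$. The inequalities $|c_j(T_j)|\leq|p|$ define an affinoid $\Sp R$ in the generic fibre of $\mathbf T$, and it contains the points $x_f$ given by the eigenforms. Every element of $R$ is a restricted power series over $\Q_p$ in the $T_j$ and the $c_j(T_j)/p$. Such a series converges in $M_h(\DD[1/p])$ and acts on $Q^jf$ by its value at $x_f$. By faithfulness, its sum depends only on the element of $R$ that it represents.
\end{proof}

\subsection{Equidistribution}
Put $d_k=\dim P_k\asymp k^{2n}$.

\begin{lemma}\label{rank}
If $A\in M_h(\DD[1/p])$ has rank $\rho$ over $\mathbb K$, then
\[
\sum_{k\leq X}d_k\,\big|\rk(A\mid P_k^h)-\rho\, d_k\big|=O(X^{4n}).
\]
\end{lemma}
\begin{proof}
First let $e\in\DD$ be non-zero. We may assume that it is non-zero modulo $p$; let $b$ be the order of its reduction. Since $\DD/p$ is a domain, left multiplication by $e$ on $\DD_X/p$ is injective on the operators of order at most $X-b$. So its kernel on $\DD_X[1/p]$ has dimension at most $\sum_{X-b<k\leq X}d_k^2$. That is,
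\[
\sum_{k\leq X}d_k\dim\ker(e\mid P_k)=O(X^{4n}).
\]
Now use Gaussian elimination and the Ore condition. This gives matrices $A_1,A_2$ such that $A_1AA_2$ is diagonal with exactly $\rho$ non-zero entries. Each $A_i$ is a product of invertible matrices and of diagonal matrices with non-zero diagonal entries. Hence $|\rk(A\mid P_k^h)-\rho d_k|$ is at most a sum of terms $\dim\ker(e\mid P_k)$, over a fixed finite list of non-zero elements $e$.
\end{proof}

\begin{theorem}\label{equi}
There are prime ideals $\q_1,\dots,\q_s$ of $R$ and positive integers $m_i$ with $\sum m_i=h$ such that, for every constructible set $\Omega\subset\Spec R$,
\[
\#\{f\in\FF(X):x_f\in\Omega\}=\Big(\frac1h\sum_{\q_i\in\Omega}m_i\Big)\#\FF(X)+O(X^{2n-1/2}).
\]
Moreover, every point $x_f$ lies in some $\Spec R/\q_i$.
\end{theorem}
\begin{proof}
Choose a maximal chain of $R$-stable subspaces of the right $\mathbb K$-vector space $\mathbb K^h$. Let $m_i$ be the dimensions of the successive quotients, and $\q_i$ their annihilators. Since $R$ is commutative, each $F\in R$ is zero or invertible on each quotient. Thus $\q_i$ is prime, and $F^h$ has rank $\rho=\sum_{F\notin\q_i}m_i$. If $F\in\bigcap\q_i$, then $F^h$ acts as zero, so $F$ vanishes at every $x_f$. This proves the last assertion.

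By inclusion--exclusion it suffices to treat $\Omega=\{F\neq0\}$. Put $\delta_k=\rk(F^h\mid P_k^h)-\rho d_k$. The rank here is the number of $f$ with $F(x_f)\neq0$ whose weight is at most $k$ and congruent to $k$ modulo $2$. So the error term is $\delta_X+\delta_{X-1}$.

This description also gives a constant $c$ such that $|\delta_X|\leq cX^{2n}$, and $|\delta_{k+2}-\delta_k|\leq cX^{2n-1}$ for $k\leq2X$. Therefore $|\delta_{X+2j}|\geq|\delta_X|/2$ for $0\leq j\leq|\delta_X|/(2cX^{2n-1})$. By Lemma \ref{rank},
\[
\frac{|\delta_X|^2}{4cX^{2n-1}}\leq\sum_{X\leq k\leq2X}|\delta_k|=O(X^{2n}).
\]
Hence $\delta_X=O(X^{2n-1/2})$.
\end{proof}

\begin{lemma}\label{stable}
The eigenforms that are not stable form a negligible set. In particular, the points $x_f$ with $f$ stable are Zariski dense in each $\Spec R/\q_i$.
\end{lemma}
\begin{proof}
Let $f\in\FF_k$ be non-stable, with $k\geq1$. The two extreme Hodge--Tate weights are not adjacent to any other, so they come from a summand $\Pi_j[1]$. The parameter therefore has another summand $\Pi'[d]$, whose infinitesimal character is bounded independently of $f$.

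The conductor of $\Pi'$ is also bounded. Indeed, at $\ell\neq p$ the Swan conductor of $V_f$ is that of its reduction, and there are finitely many reductions. At $p$ we shrink $U$ and use another odd prime in place of $p$. By Harish-Chandra's finiteness theorem, $\Pi'$ belongs to a finite set.

Fix $\ell\notin S$. We conclude that one of finitely many algebraic numbers is an eigenvalue of $\Frob_\ell$ on $V_f$. So there is a non-zero element $F$ of the spherical Hecke algebra at $\ell$, defined over $\Q$, with $F(x_f)=0$ for all these $f$.

The trace of a spherical Hecke operator $T$ on $\mathcal A(P_k)$ is a fixed finite linear combination of the numbers $\tr(\gamma\mid P_k)$ with $\gamma\in G(\Q)$. The coefficient of $\gamma=1$ is $hT(1)$. For $\gamma\neq1$, the poles of
\[
\sum_k\tr(\gamma\mid P_k)w^k=\det(1-w\gamma)^{-1}
\]
lie on the unit circle and have order at most $2n$. So $\tr(\gamma\mid P_k)=O(k^{2n-1})$. It follows that the Satake parameters at $\ell$ equidistribute for the Plancherel measure. The zero set of $F$ is a closed null set for that measure, so $\{f:F(x_f)=0\}$ has density zero. Both assertions now follow from Theorem \ref{equi}.
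\end{proof}

\section{Dihedral twists}\label{twists}

Enlarge $S$ so that the primes above it generate the class group of $K$. Let $\mathcal X$ be the set of non-trivial anticyclotomic characters of $G_K$ of $p$-power order that are trivial on all decomposition groups above $S$. Let $c$ denote a complex conjugation.

\begin{proposition}\label{twist}
Let $V_1,\dots,V_m$ be $a$-admissible representations that are absolutely irreducible over $K$, and let $\LL_j\subset H^1(\Q_p,V_j)$ be Lagrangian subspaces. Then there is $\chi\in\mathcal X$ such that
\[
s_j(\chi):=\dim S_{\LL_j,\LL_j}(K,V_j\otimes\chi)\leq1\qquad\text{for all }j .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: auxiliary characters.} For a finite set $\Sigma\supset S$, put
\[
K_i=K\big(\mu_{p^i},(\OO_K[1/\Sigma]^\times)^{1/p^i}\big),\qquad K_\infty=\bigcup K_i .
\]
Let $q\notin\Sigma$ split completely in $K_i$, and let $v\mid q$ in $K$. A surjection $(\OO_K/v)^\times\to\Z/p^i$ kills the $\Sigma$-units. So it extends to an id\`ele class character that is ramified only at $v$ and trivial above $\Sigma$. Subtracting its conjugate gives an anticyclotomic homomorphism $\lambda:G_K\to\Z/p^i$. It is totally ramified above $q$, unramified elsewhere, and trivial above $\Sigma$. In particular $\mathcal X$ is not empty.

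Choose $\chi\in\mathcal X$ with $\sum_js_j(\chi)$ minimal, and suppose that $s_1(\chi)\geq2$. We shall derive a contradiction. Let $\Sigma$ consist of $S$ and the primes where $\chi$ ramifies. We work over a large finite extension $E$ of $\Q_p$, with ring of integers $\OO$.

Put $N=V_1\otimes\chi$ and $N'=V_1\otimes\chi^{-1}$. They are paired perfectly into $E(1)$. They are not isomorphic, because $\chi^2$ ramifies at a prime outside $S$.

\smallskip
\emph{Step 2: there is $g_0\in G_{K,\Sigma}$ that fixes $K_\infty$, satisfies $\chi(g_0)=1$, and has no eigenvalue $1$ on any $V_j$.} Let $\mathbf G$ and $\mathbf H$ be the identity components of the Zariski closures, in $\mathrm{GL}(\bigoplus V_j)$, of the images of $G_K$ and of $G_{K_\infty}\cap\ker\chi$. The quotient $\mathbf G/\mathbf H$ is reductive and solvable, so it is a torus.

If $g_0$ does not exist, every element of $\mathbf H$ has the eigenvalue $1$. Then some weight $\omega$ of a maximal torus of $\mathbf G$ on $\bigoplus V_j$ is trivial on a maximal torus of $\mathbf H$. So $\omega$ is a character of $\mathbf G/\mathbf H$, and its value at any element of $\mathbf G$ is an eigenvalue of that element.

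The Lie algebra of $\Gal(K_\infty/K)$ has one-dimensional abelianization. Hence $\omega$ agrees with a power $\chi_p^\nu$ on an open subgroup of $G_K$. As $\omega$ is Hodge--Tate, $\nu$ is an integer. But purity gives $\nu=1/2$. This proves the claim.

\smallskip
\emph{Step 3: a function on the Galois group.} For a cocycle $b$ with values in $N$, let $b^c(g)=c\,b(c^{-1}gc)$. This is a cocycle with values in $N'$, and it is Selmer if $b$ is. Choose cocycles $b_1,b_2$ representing independent classes in $S_{\LL_1,\LL_1}(K,N)$. Put $b=b_1$ and $b'=b_2^c$.

The class of $b\cup b'$ in $H^2(G_{K,\Sigma},E(1))$ is locally trivial, by \eqref{pure} and because $\LL_1$ is isotropic. By class field theory it is trivial, so $b\cup b'=du$ for a continuous cochain $u$. If $g-1$ is invertible on $N$, put
\[
\Phi(g)=u(g)-\big\langle(g-1)^{-1}b(g),\,b'(g)\big\rangle .
\]
We claim that $g_0$ can be chosen so that
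\begin{equation}\label{nonzero}
\Phi(g_0)+\Phi(cg_0c^{-1})\neq0 .
\end{equation}

Let $\mathcal N\subset G_{K,\Sigma}$ be the common kernel of $\chi$ and the $V_j$. For $g,g'\in\mathcal N$, the commutator $\gamma=[g,g']$ fixes $K_\infty$, and $b,b'$ vanish on it. The equation $du=b\cup b'$ gives
\[
\Phi(g_0\gamma)-\Phi(g_0)=u(\gamma)=\langle b(g'),b'(g)\rangle-\langle b(g),b'(g')\rangle .
\]
Replacing $g_0$ by $g_0\gamma$ preserves the properties in Step 2. It changes the left side of \eqref{nonzero} by
\begin{equation}\label{form}
\langle b_1(g'),b_2^c(g)\rangle-\langle b_1(g),b_2^c(g')\rangle-\langle b_1^c(g'),b_2(g)\rangle+\langle b_1^c(g),b_2(g')\rangle .
\end{equation}

The Lie algebra of $G_{K,\Sigma}/\mathcal N$ is reductive. It acts semisimply on $N$ and $N'$, and by purity it has no invariants there. So $H^1(G_{K,\Sigma}/\mathcal N,-)$ vanishes on $N$ and $N'$, and restriction to $\mathcal N$ is injective on cohomology classes. The image of
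\[
(b_1,b_2,b_1^c,b_2^c):\mathcal N\to N^2\oplus N'^2
\]
spans a subrepresentation. If it were proper, Schur's lemma would give a non-trivial combination of $b_1,b_2$, or of $b_1^c,b_2^c$, vanishing on $\mathcal N$. So the image spans the whole space. Hence \eqref{form} is not identically zero, which proves the claim.

\smallskip
\emph{Step 4: patching.} By Chebotarev's theorem, choose primes $q_i$, split completely in $K_i$, whose Frobenius elements at the two primes of $K$ above $q_i$ tend to $g_0$ and $cg_0c^{-1}$. Let $\lambda_i:G_K\to\Z/p^i$ be as in Step 1. Put $\Lambda=\OO[[Y]]$ and $\Lambda_i=\Lambda/((1+Y)^{p^i}-1)$, with $G_K$ acting on $\Lambda_i$ by $(1+Y)^{\lambda_i}$.

Choose stable lattices $T_j\subset V_j\otimes\chi$. For $v\mid p$, choose a free $\OO$-module $L_{j,v}$ of $T_j$-valued local cocycles with $L_{j,v}[1/p]\cong\LL_j$. Consider the perfect complexes of $\Lambda_i$-modules
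\[
C_{j,i}=\Fib\Big(\RG(G_{K,\Sigma\cup\{q_i\}},T_j\otimes\Lambda_i)\oplus\bigoplus_{v\mid p}L_{j,v}\otimes\Lambda_i[-1]\to\bigoplus_{v\mid p}\RG(K_v,T_j)\otimes\Lambda_i\Big).
\]
Let $C_j$ be the analogous complex over $\OO$, formed with $G_{K,\Sigma}$ and $T_j$. Then $H^1(C_j)$ has rank $s_j(\chi)$. All reductions of complexes below are derived.

The cone of $C_j\to C_{j,i}/Y$ is a shift of the sum over $v\mid q_i$ of the complexes $\Frob_v-1:T_j(-1)\to T_j(-1)$. By Step 2, its cohomology has bounded order for large $i$. In particular the minimal free models of the $C_{j,i}$ have bounded size. Lift their matrices to $\Lambda$ and pass to a convergent subsequence. We obtain complexes $C_{j,\infty}$ of finite free $\Lambda$-modules. For each open ideal $\mathfrak a$ of $\Lambda$ and all large $i$, we have $C_{j,\infty}/\mathfrak a\simeq C_{j,i}/\mathfrak a$.

The lengths of $H^1(C_{j,\infty}/(Y,p^e))$ and $H^1(C_j/p^e)$ differ by an amount bounded independently of $e$. So $H^1(C_{j,\infty}/Y)$ has rank $s_j(\chi)$. The $\Lambda$-rank $s'_j$ of $H^1(C_{j,\infty})$ is therefore at most $s_j(\chi)$.

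\smallskip
\emph{Step 5: $s'_1<s_1(\chi)$.} Suppose that equality holds. Localizing at the prime $(Y)$, we see that $H^1(C_{1,\infty})\to H^1(C_{1,\infty}/Y)$ has finite cokernel. Hence there is $e_0$ such that, for every $e$ and all sufficiently large $i$, $p^{e_0}$ kills the cokernel of
\[
H^1\big(C_{1,i}/(Y^2,p^e)\big)\to H^1\big(C_{1,i}/(Y,p^e)\big).
\]

Let $T'\subset N'$ be the lattice dual to $T_1$. Multiply $b$ and $b'$ by a power of $p$, and $u$ by its square; this preserves \eqref{nonzero}. We may then assume that:
\begin{itemize}
\item $b$, $b'$ and $u$ take values in $T_1$, $T'$ and $\OO(1)$;
\item $b$ comes from $p^{e_0}H^1(C_1)$;
\item $b'$ is a coboundary at the places above $\Sigma\smallsetminus\{p\}$;
\item $b$ and $b'$ are coboundaries at the places above $q_i$, for large $i$.
\end{itemize}
Fix $e$, take $i$ large, and work modulo $p^e$. Then $b$ lifts to a cocycle $b+Yw$. This means that $dw=-\lambda_i\cup b$. Moreover, for $v\mid p$ the class of $w$ at $v$ lies in the image of $L_{1,v}$. The cochain
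\[
\beta=w\cup b'-\lambda_i\cup u
\]
is a $2$-cocycle with values in $(\OO/p^e)(1)$, so the sum of its local invariants is zero.

At a place above $\Sigma$ we have $\lambda_i=0$, so $\beta=w\cup b'$. Its class vanishes: above $p$ because $\LL_1$ is isotropic, and elsewhere because $b'$ is a coboundary.

At $v\mid q_i$, write $b=d\xi$. Then $w_1=w-\lambda_i\cup\xi$ is a cocycle, and
\[
\beta=w_1\cup b'-\lambda_i\cup(u-\xi\cup b').
\]
The first term is a coboundary. The cocycle $u-\xi\cup b'$ is unramified, with value $\Phi(\Frob_v)$ at Frobenius. So the invariant of $\beta$ at $v$ is, up to a fixed sign, $\lambda_i(\iota_v)\Phi(\Frob_v)$. Here $\iota_v$ is the tame inertia element corresponding to a fixed generator of $\Z_p(1)$.

The two values $\lambda_i(\iota_v)$ are units. They are equal, since conjugation by $c$ negates both $\lambda_i$ and $\Z_p(1)$. Letting $i\to\infty$ gives $\Phi(g_0)+\Phi(cg_0c^{-1})\equiv0\pmod{p^e}$. As $e$ is arbitrary, this contradicts \eqref{nonzero}.

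\smallskip
\emph{Step 6: conclusion.} By Weierstrass preparation there is a $p$-power root of unity $\zeta\neq1$ such that, for every $j$, the fibre of $C_{j,\infty}$ at $Y=\zeta-1$ has $h^1=s'_j$. The rank of a matrix does not decrease under a small perturbation. So for large $i$ the corresponding fibre of $C_{j,i}$ has $h^1\leq s'_j$. Thus $\chi'=\chi\zeta^{\lambda_i}\in\mathcal X$ satisfies
\[
\sum_js_j(\chi')\leq\sum_js'_j<\sum_js_j(\chi),
\]
contrary to the choice of $\chi$.
\end{proof}

\section{Minimalist conjecture}\label{proofs}

Take $a=n-1$. By Lemma \ref{stable}, each affinoid domain $R/\q_i$ satisfies the hypotheses of Theorem \ref{two}. Let $Z_i$ be its set of $a$-admissible points.

\medskip
\noindent\textbf{Proof of Theorem \ref{densityone}:}
Irreducibility over $K$ is a Zariski open condition. Call $i$ \emph{relevant} if it holds at some point of $\Spec R/\q_i$. For each relevant $i$, apply Theorem \ref{two} to $R/\q_i$. Choose a point $y_i$ of the resulting ring $R'[1/F]$, lying above $Z_i$, at which the representation is irreducible over $K$.

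Consider the pairs $(M_y,\LL_{\pm,y})$, for both signs and for all conjugates $y$ of all the $y_i$. There are finitely many, so Proposition \ref{twist} gives one character $\chi$ for all of them. By Proposition \ref{semitwist} and Shapiro's lemma, for each relevant $i$ there is a dense open set $\Omega_i\subset\Spec R/\q_i$ such that
\[
r(V_x\otimes\sigma)=\dim H^1_f(K,V_x\otimes\chi)\leq1\qquad\text{for }x\in Z_i\cap\Omega_i .
\]
For the other $i$, put $\Omega_i=\Spec R/\q_i$.

Suppose that $V_f|_{G_K}$ is irreducible and $r(V_f\otimes\sigma)\geq2$. Then $V_f$ is $a$-admissible, so $x_f$ lies outside $\bigcup\Omega_i$. The complement of this union is constructible and contains no $\q_i$. By Theorem \ref{equi}, these $f$ form a negligible set. \qed

\begin{proposition}\label{spread}
Let $f_0$ be tempered. The stable $f$ that satisfy both
\[
\dim S_I(V_f)\leq\dim S_I(V_{f_0})\quad\text{and}\quad\dim S_{J,I}(K,V_f)\leq\dim S_{J,I}(K,V_{f_0})
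\]
have lower density at least $1/h$.
\end{proposition}
\begin{proof}
By Theorem \ref{equi}, $x_{f_0}\in Z_i$ for some $i$. By Proposition \ref{semi}, both inequalities hold at all points of $Z_i$ in a dense open subset of $\Spec R/\q_i$. Now apply Theorem \ref{equi} and Lemma \ref{stable}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{relative}:}
For $f$ as in Proposition \ref{spread}, Lemma \ref{PT}(1) gives
\[
r(V_f)\leq\dim S_I(V_f)+1\leq\dim S_I(V_{f_0})+1\leq r(V_{f_0})+1. \tag*{\qed}
\]

\section{Selmer ranks zero and one}\label{cases}

We recall the multiplicity formula for a parameter $\phi=\Pi_1\boxplus\dots\boxplus\Pi_n$, where the $\Pi_j$ are distinct cuspidal representations of $\mathrm{PGL}_2$ \cite{Ar,Is}. At each place $v$, the members of the $L$-packets of $\phi_v$ on all inner forms of $\mathrm{SO}(2n+1)$ are indexed by the characters $\epsilon_v$ of the local component group. The value of $\epsilon_v$ on the central element is the Hasse invariant of the inner form. The global component group is $(\Z/2)^n$, with one generator $e_j$ for each $\Pi_j$. If $\prod_v\epsilon_v$ is trivial on it, then the local inner forms come from a global one, and the corresponding representation is automorphic.

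\medskip
\noindent\textbf{Proof of Theorem \ref{positive}:}
Let $E=X_0(11)$, so that $L(E,1)\neq0$. By \cite{BFH} there is an imaginary quadratic field $K$, in which $2$, $11$ and $p$ split, with $L'(E\otimes\eta,1)\neq0$. By Gross--Zagier and Kolyvagin \cite{GZ,Ko}, $r(V_pE)=0$, and the Selmer group of $V_pE\otimes\eta$ is spanned by a point of infinite order. This point has non-zero image in $H^1(\Q_p,V_pE)$. Lemma \ref{PT}, with $n=1$ and $a=0$, gives $S_{J,I}(K,V_pE)=0$. In this case $I=0$ and $J$ is the whole local cohomology group.

Transfer $E$ to the definite quaternion algebra of discriminant $11$, and apply Proposition \ref{spread} with $n=1$. We obtain a newform $g_n$ with trivial character and weight $2(n+k)$, for some $k\geq0$. It is a discrete series at $11$, and its Selmer group over $K$ with no condition at $\p$ and the zero condition at $\bar\p$ vanishes.

For $1\leq j\leq n-1$, choose distinct large primes $\ell_j$, inert in $K$ and prime to the level of $g_n$. By \cite[Theorem 2]{MiR} there is a newform $g_j$ of weight $2j$ and level $\Gamma_0(\ell_j)$ with $L(g_j,j)L(g_j\otimes\eta,j)\neq0$. Write $V_{g_j}$ for the self-dual twist of the representation of $g_j$. Kato's theorem \cite[Theorem 14.2]{Ka} gives $H^1_f(K,V_{g_j})=0$.

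The representation $V_0=\bigoplus_{j=1}^nV_{g_j}$ is $(n-1)$-admissible. We compute $I$ and $J$ with $a=n-1$ on each summand, using (F2). For $j<n$ both equal $H^1_f(\Q_p,V_{g_j})$. For $j=n$ we have $I=0$ and $J=H^1(\Q_p,V_{g_n})$. Therefore $S_{J,I}(K,V_0)=0$.

Let $\phi$ be the parameter given by $g_1,\dots,g_n$, and put $\ell_n=11$. Let $\epsilon_\infty$ be the character attached to the representation $H_k$ of the compact form. At $\ell_j$ the form $g_j$ is a discrete series and the others are unramified. So the local component group has order two, $e_j$ generates it, and the other $e_i$ map to zero. Put $\epsilon_{\ell_j}(e_j)=\epsilon_\infty(e_j)$, and take $\epsilon_v=1$ at all remaining places. The multiplicity formula gives a positive definite $Q$, a level $U_0$, and a tempered eigenform $f_0$ with $V_{f_0}\cong V_0$.

Shrink $U_0$ so that the composite of $\eta$ with the spinor norm is trivial on it, and let $U\subset U_0$. Multiplication by this character is an involution of each $\mathcal A(H_k)$. It preserves stability and replaces $V_f$ by $V_f\otimes\eta$.

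Let $\FF'$ be the set of stable $f$ with $\{r(V_f),r(V_f\otimes\eta)\}=\{0,1\}$. By Proposition \ref{spread} and Lemma \ref{PT}(2), $\FF'$ has lower density at least $1/h$. The involution shows that, in each weight, exactly half of the members of $\FF'$ have rank zero and half have rank one. \qed

\end{document}
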